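\documentclass{amsart}
\usepackage{amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sH}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{Betti numbers of periodic monopole spaces}
\author{Claude}
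\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Betti numbers of the generic moduli spaces of multiplicative Higgs bundles and of difference connections on the line, for any semisimple group and any minuscule singularities. These are the algebraic models of the moduli spaces of periodic monopoles. The answer is a sum of Tutte polynomials over closed lattice polygons, and it does not depend on the degree.
\end{abstract}
\maketitle

\section{Introduction}

This paper computes the rational cohomology groups of moduli spaces of periodic monopoles with Dirac singularities, in their algebraic form. We cut these spaces into pieces indexed by closed polygons and show that each piece has the cohomology of a toric hyperk\"ahler variety. The argument does not use spectral curves and is the same for all root systems.

Let $G$ be a connected semisimple complex group of rank $r$, with Borel subgroup $B=TU$, root system $R\supset R^+$ and Weyl group $W$. Let $\Lambda$ be the cocharacter lattice of $T$, let $Q\subset\Lambda$ be the coroot lattice and let $\ft=\Lambda\otimes\C$. We fix nonzero minuscule coweights $\lambda_1,\dots,\lambda_k\in\Lambda$ with $k\ge1$, points $z_1,\dots,z_k\in\C$ which need not be distinct, a translation $\sigma(z)=z+\eps$, and an element $g\in T$ with $\alpha(g)\ne1$ for all $\alpha\in R$. A \emph{difference connection} is a chain of $G$-bundles on $\PP^1$
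\begin{equation}\label{eq:chain}
E_0\overset{\varphi_1}{\dashleftarrow}E_1\overset{\varphi_2}{\dashleftarrow}\cdots
\overset{\varphi_k}{\dashleftarrow}E_k\overset{\psi}{\longleftarrow}\sigma^*E_0 .
\end{equation}
Here $\psi$ is an isomorphism and $\varphi_i$ is a modification of type $\lambda_i$ at $z_i$, that is, an isomorphism away from $z_i$ which equals $(z-z_i)^{\lambda_i}$ in suitable local trivializations. For $\eps=0$ this is a multiplicative Higgs bundle. Put $A=\varphi_1\cdots\varphi_k\psi$. A \emph{framing} is a point $e$ in the fiber of $E_0$ at $\infty$ such that $A(\infty)e=eg$. In a local trivialization extending $e$ we have
\[
A(z)=(1+A_1z^{-1}+\cdots)\,g,\qquad A_1\in\operatorname{Lie}G .
\]
Another such trivialization changes $A_1$ by an element of the image of $\Ad g-1$. So the $\ft$-component $\Phi$ of $A_1$ is well defined. We call it the \emph{exponent}.

Let $\cY$ be the stack of framed difference connections. The torus $T$ acts on it by changing the framing, and for $\zeta\in\ft$ we set
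\[
\cM=[\Phi^{-1}(\zeta)/T]=\coprod_{d\in\Lambda/Q}\cM(d),
\]
where $d$ is the degree of $E_0$. No condition is imposed on the splitting type of the bundles. We always assume that $\zeta$ is \emph{generic}: for all $\mu_i\in W\lambda_i$ and $\nu\in\Lambda$, the element
\begin{equation}\label{eq:generic}
\zeta+\sum_iz_i\mu_i-\eps\nu
\end{equation}
lies in no proper subspace of $\ft$ spanned by coroots.

The stack $\cM$ is the reduced moduli space of Elliott and Pestun \cite{EP}, taken at a generic value of the moment map. For general linear groups see also \cite{AB}. It is the algebraic counterpart of a moduli space of monopoles on $\R^2\times S^1$ with Dirac singularities of charges $\lambda_i$; see \cite{CK1,Fo} for these monopoles and \cite{CH,EP,Mo} for the correspondence. For simply laced $G$ it is the Seiberg--Witten integrable system of a superconformal quiver gauge theory \cite{NP}. We use only the algebraic definition.

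Cherkis and Kapustin \cite{CK2} studied the topology of the examples of real dimension four. In type $A$ the Nahm transform \cite{CK1} relates periodic monopoles to Hitchin systems on a punctured sphere. The Betti numbers of moduli spaces of parabolic Higgs bundles were found by Mellit \cite{Me}, following the counts of Higgs bundles in \cite{Sch,MS}. That route is specific to vector bundles, and we know of no earlier formula for the other types.

Our formula requires some notation. Fix $p\in\Lambda\otimes\Q$ with $0<\ang{\beta,p}<1$ for all $\beta\in R^+$. A \emph{polygon} is a sequence $\gamma=(x_0,\dots,x_k)$ in $p+\Lambda$ such that
\[
x_k=x_0,\qquad \mu_i:=x_{i-1}-x_i\in W\lambda_i .
\]
We write $x_i=p+\nu_i$, and call the class of $\nu_0$ in $\Lambda/Q$ the degree of $\gamma$. No vertex lies on a root hyperplane. For $\beta\in R^+$ let $2e_\beta$ be the number of edges $[x_{i-1},x_i]$ which cross the hyperplane $\beta^\perp$. Let $\cA(\gamma)$ be the list of vectors in which each $\beta$ occurs $e_\beta$ times, and put
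\[
\sH_\gamma(q)=\sum_{\substack{S\subset\cA(\gamma)\\ S\text{ spans }\ft^*}}(q-1)^{|S|-r}.
\]
If $\cA(\gamma)$ spans $\ft^*$, this is the value at $(1,q)$ of its Tutte polynomial, so its coefficients are nonnegative. Otherwise it is zero. If $\gamma$ crosses $\beta^\perp$ then $|\ang{\beta,x_0}|<k$, so only finitely many $\sH_\gamma$ are nonzero. Finally let
\[
D=\sum_{i=1}^k\sum_{\beta\in R^+}|\ang{\beta,\lambda_i}| .
\]

\begin{theorem}\label{th:main}
The stack $\cM(d)$ is a smooth separated Deligne--Mumford stack of finite type and of pure dimension $D-2r$. Its rational cohomology is spanned by classes of algebraic cycles, and
\begin{equation}\label{eq:main}
\sum_j\dim H^j(\cM(d),\Q)\,t^j=t^{D-2r}\sum_{\deg\gamma=d}\sH_\gamma(t^{-2}).
\end{equation}
\end{theorem}

The same formula therefore holds for the coarse moduli space. It does not involve $z_i,\eps,g$ or $\zeta$. In particular, multiplicative Higgs bundles and difference connections have the same Betti numbers. The Euler characteristic is the number of pairs consisting of a polygon $\gamma$ of degree $d$ and a basis of $\ft^*$ taken from $\cA(\gamma)$.

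\begin{theorem}\label{th:degree}
\begin{enumerate}
\item The Betti numbers of $\cM(d)$ are independent of $d$.
\item Suppose that $R$ is irreducible. Then $\cM(d)$ is nonempty if and only if $\sum_i\lambda_i\in Q$, and in this case it is connected.
\end{enumerate}
\end{theorem}

The minuscule coweights are those for which the space of modifications is smooth and complete. They exist in the types $A,B,C,D,E_6$ and $E_7$. We do not treat the singular spaces attached to other coweights, nor connections which are singular at $\infty$.

Smoothness of $\cY$ and separatedness of $\cM$ are proved in section \ref{sec:conn}. The strata are constructed in section \ref{sec:strata} and their cohomology is found in section \ref{sec:exp}. Both theorems are proved in section \ref{sec:count}.

\section{Difference connections}\label{sec:conn}

\subsection{Homological properties}
The modifications of type $\lambda$ of a given bundle at a given point form a flag variety of dimension $\sum_{\beta\in R^+}|\ang{\beta,\lambda}|$. In the next proof Serre duality turns an obstruction into a Higgs field twisted by a line bundle of negative degree, and such a field is nilpotent. This observation is used in \cite{MS} to count twisted Higgs bundles.

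\begin{proposition}\label{pr:smooth}
The stack $\cY$ is smooth of pure dimension $D$.
\end{proposition}

\begin{proof}
Let $\cB$ be the smooth stack of $G$-bundles on $\PP^1$ with a point in the fiber at $\infty$. Its tangent space at $E$ is $H^1(\ad E(-\infty))$. By means of the Killing form, the dual space is $H^0(\ad E\otimes K(\infty))$, where $K$ is the canonical bundle.

Let $\cH$ be the stack of chains $(E_0,\dots,E_k,\varphi_1,\dots,\varphi_k)$ with a point $e$ in the fiber of $E_0$ at $\infty$. It is a tower of flag bundles over $\cB$, of relative dimension $D$. Put $\varphi=\varphi_1\cdots\varphi_k$ and define $\pi,\pi'\colon\cH\to\cB$ by
\[
\pi=(\sigma^*E_0,\,e),\qquad \pi'=(E_k,\,\varphi^{-1}(eg)).
\]
Then $\cY=\cH\times_{\cB\times\cB}\cB$. It suffices to show that $d\pi-d\pi'$ is surjective on tangent spaces at each point of $\cY$.

Let a covector annihilate the image. Write it as $\psi(\sigma^*\eta)$ with $\eta\in H^0(\ad E_0\otimes K(\infty))$. Choose $x\in\C$ different from all $z_i$. A Laurent section $a$ of $\ad E_0$ at $x$ gives a tangent vector to $\cH$, obtained by regluing all the bundles $E_i$ at $x$ along $a$. The values of our covector on its images under $d\pi$ and $d\pi'$ are
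\[
\Res_x(a,\eta)\qquad\text{and}\qquad\Res_x\bigl(a,\Ad(A)\sigma^*\eta\bigr).
\]
They agree for every $a$, so $\eta=\Ad(A)\sigma^*\eta$.

Suppose that $\eta\ne0$. In a trivialization extending $e$, write $\eta=(cz^{-m}+\cdots)dz$ with $c\neq0$. Comparing leading terms gives $\Ad(g)c=c$, so $c\in\ft$. On the other hand $K(\infty)$ has degree $-1$. Hence every homogeneous invariant polynomial of positive degree vanishes on $\eta$, and therefore on $c$. Thus $c$ is also nilpotent, a contradiction.
\end{proof}

\subsection{Irreducibility}

\begin{lemma}\label{lm:irr}
For a geometric point of $\cM$, the bundle $E_0$ has no $A$-invariant reduction to a proper parabolic subgroup.
\end{lemma}

\begin{proof}
Suppose that there is such a reduction to $P$, which we may take to be maximal. The fixed points of $g$ on $G/P$ are fixed by $T$. After conjugating $P$ we may therefore assume that $T\subset P$ and that $e$ belongs to the reduction. Let $\chi$ be a nontrivial character of $P$.

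The reduction induces reductions of all $E_i$, and $\chi$ gives line bundles $L_i$. We have $\deg L_0=\ang{\chi,\nu}$ for some $\nu\in\Lambda$. By the Bruhat decomposition, the rational map $L_i\dashrightarrow L_{i-1}$ has order $\ang{\chi,\mu_i}$ at $z_i$ for some $\mu_i\in W\lambda_i$. So in the standard trivialization of $L_0$ near $\infty$,
\[
\chi(A)=\chi(g)\,(1+\eps/z)^{\ang{\chi,\nu}}\prod_i(1-z_i/z)^{\ang{\chi,\mu_i}} .
\]
The coefficient of $z^{-1}$ shows that $\chi$ vanishes on \eqref{eq:generic}. This is impossible, since the kernel of $\chi$ on $\ft$ is spanned by coroots.
\end{proof}

\begin{corollary}\label{cr:sep}
The stack $\cM$ is separated.
\end{corollary}

\begin{proof}
This is the usual argument for stable objects. Take two families over a discrete valuation ring and an isomorphism between their generic fibers. At the generic point of the special fiber of $\PP^1$, the two bundles $E_0$ have a relative position, which is a dominant coweight. If it is nonzero, it determines a canonical reduction of each special fiber to a proper parabolic subgroup. Both maps $A$ are isomorphisms at this point and they are identified by the given isomorphism, so the reduction is $A$-invariant. This contradicts Lemma \ref{lm:irr}.

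The isomorphism between the bundles $E_0$ thus extends outside codimension two. It extends everywhere because $G$ is affine. The same holds for each $E_i$, and compatibility with the remaining data is a closed condition.
\end{proof}

\section{The strata}\label{sec:strata}

\subsection{Bundles with a flag}
A \emph{flag} on a $G$-bundle is a reduction of its fiber at $\infty$ to $B$. Let $I^+\subset I\subset G(\C[[z^{-1}]])$ be the preimages of $U\subset B$. We choose root homomorphisms $u_\alpha\colon\C\to G$ whose derivatives $X_\alpha$ satisfy $[X_\alpha,X_{-\alpha}]=\alpha^\vee$.

For $\nu\in\Lambda$, let $\cE_\nu$ be the bundle with transition function $z^{-\nu}$ from the chart $\C$ to the chart at $\infty$, with its standard flag. The Birkhoff decomposition \cite[Ch.~8]{PS}
\[
G(\C((z^{-1})))=\coprod_{\nu\in\Lambda}I\,z^{-\nu}\,G(\C[z])
\]
says that every bundle with a flag is isomorphic to $\cE_\nu$ for a unique $\nu$. We call $\nu$ its \emph{type}. Written in the chart at $\infty$, the automorphism group of $\cE_\nu$ is $I\cap z^{-\nu}G(\C[z])z^{\nu}=\cU_\nu T$. Here $\cU_\nu\subset I^+$ is the unipotent group which is, as a variety, the product of the subgroups
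\begin{equation}\label{eq:aut}
u_\alpha(\C z^{-j}),\qquad \alpha\in R,\quad j\in\Z,\quad -\ang{\alpha,p}<j\le\ang{\alpha,\nu}.
\end{equation}
Each type is locally closed in the stack of bundles with a flag, and the other types in its closure have automorphism groups of larger dimension.

\begin{lemma}\label{lm:mod}
Let $\lambda$ be minuscule and $x\in\C$. The variety of modifications $E'\dashrightarrow\cE_\nu$ of type $\lambda$ at $x$ is a disjoint union of affine spaces indexed by $\mu\in W\lambda$. Over the space with index $\mu$, the family $E'$ with its induced flag is the constant family $\cE_{\nu-\mu}$. In the charts at $\infty$ the modification is
\begin{equation}\label{eq:mod}
\prod_{\alpha}u_\alpha\bigl(c_\alpha z^{-\ang{\alpha,\nu}}\bigr)\cdot(1-x/z)^\mu\in I^+ .
\end{equation}
The product runs over the roots with $\ang{\alpha,\mu}=1$ and $\ang{\alpha,\nu+p}>0$, and the $c_\alpha$ are coordinates on the affine space.
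\end{lemma}

\begin{proof}
Decompose the flag variety of modifications into Bruhat cells for the positive system $\{\alpha:\ang{\alpha,\nu+p}>0\}$. In the chart $\C$, the points of the cell with index $\mu$ are uniquely written as $u\cdot(z-x)^\mu$, where $u=\prod u_\alpha(c_\alpha)$ over the indicated roots. These factors commute because $\mu$ is minuscule. The element \eqref{eq:mod} equals $z^{-\nu}u\,(z-x)^\mu z^{\nu-\mu}$, and it lies in $I^+$ by \eqref{eq:aut}. This identifies the source with $\cE_{\nu-\mu}$.
\end{proof}

\subsection{Normal form}
Put $\cX=[\cY/T]$. The map $U\to Ug$, $v\mapsto vgv^{-1}$, is an isomorphism of varieties. So $\cX$ is the stack of chains \eqref{eq:chain} with a flag on $E_0$ which is preserved by $A(\infty)$, such that the image of $A(\infty)$ in $B/U=T$ is $g$.

Transport the flag to every $E_i$, and let $\nu_i$ be the resulting type. The bundles $\sigma^*E_0$ and $E_0$ have the same type. By Lemma \ref{lm:mod}, the points $x_i=p+\nu_i$ therefore form a polygon, whose degree is that of $E_0$. We obtain a decomposition of $\cX$ into reduced locally closed substacks $\cX_\gamma$.

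Let $C_\gamma$ be the vector space with coordinates $c_{i,\alpha}$, where
\[
1\le i\le k,\qquad \ang{\alpha,\mu_i}=1,\qquad \ang{\alpha,x_{i-1}}>0 .
\]
The torus $T$ scales $c_{i,\alpha}$ by $\alpha$.

\begin{proposition}\label{pr:normal}
We have $\cX_\gamma\simeq[C_\gamma/T]$. Under this isomorphism, $A$ is given at $\infty$ by
\begin{equation}\label{eq:normal}
A(z)=\prod_{i=1}^k\Bigl(\prod_\alpha u_\alpha\bigl(c_{i,\alpha}z^{-\ang{\alpha,\nu_{i-1}}}\bigr)\cdot(1-z_i/z)^{\mu_i}\Bigr)\cdot g\,(1+\eps/z)^{\nu_0}.
\end{equation}
\end{proposition}

\begin{proof}
We write all maps in the charts at $\infty$ and put $\cU=\cU_{\nu_0}$. Once $E_0$ is identified with $\cE_{\nu_0}$, Lemma \ref{lm:mod} parametrizes the modifications $\varphi_i$ by $C_\gamma$ and identifies each $E_i$ with $\cE_{\nu_i}$. Since $\varphi_i\in I^+$, the admissible maps $\psi$ are
\[
\psi=n\,g\,(1+\eps/z)^{\nu_0},\qquad n\in\cU .
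\]
Hence $\cX_\gamma=[(C_\gamma\times\cU)/\cU T]$. The torus acts by conjugation. An element $h=h_0\in\cU$ sends $(\varphi_i,\psi)$ to $(\varphi_i',\psi')$, where
\begin{equation}\label{eq:action}
h_{i-1}\varphi_i=\varphi_i'h_i,\quad h_i\in\cU_{\nu_i},\qquad \psi'=h_k\,\psi\,(\sigma^*h)^{-1},
\end{equation}
and $\varphi'_i$ again has the form \eqref{eq:mod}. It suffices to prove that the $T$-equivariant map
\[
a\colon\cU\times C_\gamma\to C_\gamma\times\cU,\qquad(h,c)\mapsto h\cdot(c,1),
\]
is an isomorphism.

Let the parameters $z_i$ and $\eps$ vary. They enter polynomially, so $a$ becomes a polynomial map between vector spaces which is the identity on these $k+1$ further coordinates. For real $s>0$ consider the automorphism
\begin{equation}\label{eq:scaling}
f(z)\mapsto s^p f(z/s)\,s^{-p}
\end{equation}
of $I$. It multiplies the coefficient $c$ of $u_\alpha(cz^{-j})$ by $s^{j+\ang{\alpha,p}}$, and it preserves \eqref{eq:action} if $z_i$ and $\eps$ are multiplied by $s$. Thus $a$ is homogeneous for a grading in which all coordinates have positive rational degree. By the graded Nakayama lemma, it is an isomorphism as soon as its differential at the origin is invertible.

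At the origin $\varphi_i=1$ and $\psi=g$. Take $h=u_\alpha(cz^{-j})$ in one of the subgroups \eqref{eq:aut} of $\cU$. If $j\le\ang{\alpha,\nu_i}$ for all $i$, then all $h_i$ equal $h$ and
\[
\psi'=u_\alpha\bigl((1-\alpha(g))cz^{-j}\bigr)g .
\]
Otherwise let $i$ be the first index with $j>\ang{\alpha,\nu_i}$. Then $j=\ang{\alpha,\nu_{i-1}}$ and $\ang{\alpha,\mu_i}=1$. So $\varphi'_i=h$ and $h_i=\dots=h_k=1$, which gives
\[
\psi'=u_\alpha\bigl(-\alpha(g)cz^{-j}\bigr)g .
\]
The block of the differential from $\cU$ to $\cU$ is therefore diagonal with nonzero entries. Since $a(1,c)=(c,1)$ for all values of the parameters, the differential is invertible.
\end{proof}

Let $n(\gamma)=\sum_\beta e_\beta$ be the length of the list $\cA(\gamma)$.

\begin{corollary}\label{cr:codim}
The stack $\cX_\gamma$ is smooth, of codimension $D/2-n(\gamma)$ in $\cX$.
\end{corollary}

\begin{proof}
For $\beta\in R^+$, the numbers $\ang{\beta,x_i}$ form a closed walk with steps $0,\pm1$ which avoids $\Z$. The coordinates $c_{i,\pm\beta}$ correspond to the downward steps from a positive number and the upward steps from a negative number. Each unit interval is traversed equally often in both directions. So we count all $2e_\beta$ steps across $0$, and half of the other nonzero steps. This makes $e_\beta+\frac12\sum_i|\ang{\beta,\mu_i}|$ coordinates. Hence $\dim C_\gamma=n(\gamma)+D/2$, and Proposition \ref{pr:smooth} gives the result.
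\end{proof}

\section{The exponent on a stratum}\label{sec:exp}

Fix a polygon $\gamma$. For the grading defined by \eqref{eq:scaling}, the coordinate $c_{i,\alpha}$ has degree $\ang{\alpha,x_{i-1}}$, which is positive and is not an integer. The degree is less than $1$ exactly when the $i$th edge crosses $\alpha^\perp$. The coordinates of degree less than $1$ thus define a direct summand
\[
V=\bigoplus_{\beta\in R^+}V_\beta
\]
of $C_\gamma$, where $V_\beta$ has the weights $\beta$ and $-\beta$, each with multiplicity $e_\beta$. We will show that the exponent behaves like the moment map of this representation.

For $\chi\in\Lambda$, let $V^\chi$ be the subspace fixed by $\chi$, and let $\ft_\chi$ be the span of the coroots $\beta^\vee$ with $\ang{\beta,\chi}=0$. If $\chi\ne0$ then $\ft_\chi\ne\ft$.

\subsection{Critical points}

\begin{proposition}\label{pr:exp}
On $C_\gamma$ we have $\Phi=\Phi_\gamma-\sum_iz_i\mu_i+\eps\nu_0$, where $\Phi_\gamma\colon V\to\ft$ is a $T$-invariant polynomial map, homogeneous of degree $1$ for the above grading. Moreover:
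\begin{enumerate}
\item $\Phi_\gamma(V^\chi)\subset\ft_\chi$ for every $\chi\in\Lambda$.
\item The quadratic term of the Taylor series of $\Phi_\gamma$ at $0$ is $\sum_\beta q_\beta\,\beta^\vee$, where $q_\beta$ is a nondegenerate quadratic form on $V_\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
With $A$ as in \eqref{eq:normal}, there is a unique $v\in U$ such that $v^{-1}A(\infty)v=g$, and it depends polynomially on the coordinates. The exponent is the $\ft$-component of the coefficient of $z^{-1}$ in $v^{-1}Avg^{-1}$. It is $T$-invariant. By \eqref{eq:scaling} it is homogeneous of degree $1$ in the variables $c_{i,\alpha},z_i,\eps$. A monomial of degree $1$ either is one of $z_i,\eps$, or involves only coordinates of $V$. Setting $c=0$ gives the first assertion. From now on we may take $z_i=\eps=0$.

(1) Let $L$ be the derived group of the centralizer of $\chi$. On $V^\chi$ the loop $Ag^{-1}$ takes values in $L$, and $v\in U\cap L$. So $v^{-1}Avg^{-1}$ takes values in $L$. The $\ft$-component of $\operatorname{Lie}L$ is $\ft_\chi$.

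(2) A $T$-invariant quadratic monomial involves only one $V_\beta$, so we may restrict to $V_\beta$. Put $m=e_\beta$. Then $Ag^{-1}$ is a product of factors
\[
u_\beta(a_1),\dots,u_\beta(a_m)\qquad\text{and}\qquad u_{-\beta}(b_1/z),\dots,u_{-\beta}(b_m/z).
\]
The two kinds of factors alternate, because the directions in which $\gamma$ crosses $\beta^\perp$ alternate. Let $s=a_1+\dots+a_m$, and let $s_l$ be the sum of those $a_j$ which precede $b_l$. Then
\[
A=\Bigl(1+z^{-1}\sum_lb_l\Ad(u_\beta(s_l))X_{-\beta}+\cdots\Bigr)u_\beta(s)\,g,
\qquad v=u_\beta(\kappa s),\quad\kappa=\frac1{1-\beta(g)} .
\]
The $\ft$-component of $\Ad(u_\beta(y))X_{-\beta}$ is $y\beta^\vee$. Therefore
\[
\Phi_\gamma|_{V_\beta}=\sum_{l=1}^m b_l\,(s_l-\kappa s)\,\beta^\vee .
\]
If the product starts with $a_1$, then $s_1,\dots,s_m=s$ is a basis of the linear forms in the $a_j$. If it starts with $b_1$, then $s_1=0$ and $s_2,\dots,s_m,s$ is such a basis. Since $\kappa\ne0,1$, the forms $s_l-\kappa s$ are linearly independent in both cases.
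\end{proof}

\begin{corollary}\label{cr:subm}
The map $\Phi_\gamma$ is a submersion at every point of $V$ with finite stabilizer in $T$.
\end{corollary}

\begin{proof}
Let $0\ne\xi\in\ft^*$ and $f=\ang{\xi,\Phi_\gamma}$. The roots $\beta$ with $\ang{\xi,\beta^\vee}=0$ span a proper subspace which contains no other roots. So they are exactly the roots orthogonal to some nonzero $\chi\in\Lambda$. It suffices to show that the critical locus of $f$ is $V^\chi$.

Let $V'$ be the sum of the $V_\beta$ with $\ang{\beta,\chi}\ne0$. By Proposition \ref{pr:exp}(1), $f$ vanishes on $V^\chi$. Being $\chi$-invariant, it has no terms which are linear in the coordinates of $V'$. So $V^\chi$ is critical. By Proposition \ref{pr:exp}(2), the Hessian of $f$ at $0$ is nondegenerate on $V'$. Near $0$, the partial derivatives along $V'$ therefore cut out a manifold of dimension $\dim V^\chi$, which must be $V^\chi$. The claim thus holds near $0$. It holds everywhere, since $f$ is homogeneous and all coordinates have positive degree.
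\end{proof}

\subsection{Comparison with a toric variety}
Choose a character $\theta$ of $T$ which lies in no proper subspace spanned by roots. Let $V^\theta\subset V$ be the open set of points such that $\theta$ belongs to the cone generated by the weights of their nonzero coordinates. This is the semistable locus for $\theta$, and all of its points are stable. So $T$ acts properly on $V^\theta$ with finite stabilizers, and $V^\theta/T$ is projective over $\operatorname{Spec}\C[V]^T$. It is the Lawrence toric variety of $\cA(\gamma)$, and it is nonempty if and only if $\cA(\gamma)$ spans $\ft^*$.

\begin{theorem}[Hausel--Sturmfels \cite{HS}]\label{th:HS}
Suppose that $\cA(\gamma)$ spans $\ft^*$. The ring $H^*_T(V^\theta,\Q)$ is generated by the Chern classes of characters of $T$. Its dimension in degree $2j$ is the $j$th entry of the $h$-vector of the independence complex of the matroid dual to $\cA(\gamma)$.
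\end{theorem}

The dual matroid has rank $n(\gamma)-r$, and its independent sets are the complements of the spanning sets of $\cA(\gamma)$. So for every $\gamma$,
\begin{equation}\label{eq:HS}
\sum_j\dim H^j_T(V^\theta,\Q)\,t^j=t^{2(n(\gamma)-r)}\,\sH_\gamma(t^{-2}).
\end{equation}

The next proof follows the comparison of the fibers of a moment map in \cite{CBVdB} and in Nakajima's appendix to that paper. It uses only homogeneity and smoothness, so it applies although $\Phi_\gamma$ is not quadratic.

\begin{proposition}\label{pr:fiber}
Suppose that $\zeta'\in\ft$ lies in no proper subspace spanned by coroots. Then $F=\Phi_\gamma^{-1}(\zeta')$ is contained in $V^\theta$, and restriction gives an isomorphism $H^*_T(V^\theta,\Q)\simeq H_T^*(F,\Q)$.
\end{proposition}

\begin{proof}
Let $y\in V\setminus V^\theta$. The weights of its nonzero coordinates lie in a closed half-space. So the limit $y_0=\lim_{s\to0}\chi(s)y$ exists for some nonzero $\chi\in\Lambda$. Then $\Phi_\gamma(y)=\Phi_\gamma(y_0)\in\ft_\chi$ by Proposition \ref{pr:exp}(1), and so $y\notin F$.

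Let $T_+\simeq\R_{>0}^r$ be the noncompact factor of $T$. It acts freely and properly on $V^\theta$, so $Z=V^\theta/T_+$ is a manifold. By Corollary \ref{cr:subm}, $\Phi_\gamma$ induces a submersion $f\colon Z\to\ft$. It suffices to prove that the inclusion $f^{-1}(\zeta')\subset Z$ is a weak homotopy equivalence.

The grading of $V$ gives a scaling action of $\R_{>0}$ on $Z$. Choose monomials $m_j$ generating $\C[V]^T$, and positive even integers $a_j$ such that $\varrho=\sum_j|m_j|^{a_j}$ is homogeneous. This is a smooth proper function on $Z$, of positive degree. Scaling preserves $f^{-1}(0)$, so $(f,\varrho)$ is a submersion at the points where $f=0$ and $\varrho=1$. The set $\{\varrho=1\}$ is compact. Hence there is $\delta>0$ such that $(f,\varrho)$ is a submersion wherever $|f|<\delta$ and $\varrho=1$. By scaling, the same holds wherever $|f|<\delta$ and $\varrho\ge1$. After scaling $\zeta'$ we may assume that $|\zeta'|<\delta$.

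Let $\Omega=\{\varrho\le1,\ |f|<\delta\}$ and $\Omega'=\Omega\cap f^{-1}(\zeta')$. We check three inclusions.
\begin{itemize}
\item $\Omega'\subset f^{-1}(\zeta')$ is a homotopy equivalence, because the proper function $\varrho$ has no critical value $\ge1$ on this fiber.
\item $\Omega'\subset\Omega$ is a homotopy equivalence. Indeed, by Ehresmann's theorem for manifolds with boundary, $\Omega$ is a fiber bundle over the ball of radius $\delta$.
\item $\Omega\subset Z$ is a weak homotopy equivalence. Indeed, $Z$ is the increasing union of the interiors of the sets $s\cdot\Omega$ for $s\ge1$, and scaling by $s^{-1}$ is a homotopy inverse to $\Omega\subset s\cdot\Omega$.
\end{itemize}
Together these prove the claim.
\end{proof}

\section{Counting polygons}\label{sec:count}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\cM_\gamma=\cM\cap\cX_\gamma$ and $\zeta'=\zeta+\sum_iz_i\mu_i-\eps\nu_0$. By Propositions \ref{pr:normal} and \ref{pr:exp}, the stack $\cM_\gamma$ is a vector bundle over $[\Phi_\gamma^{-1}(\zeta')/T]$. Since $\zeta$ is generic, Proposition \ref{pr:fiber} applies. So $\cM_\gamma$ has finite stabilizers, and it is empty unless $\cA(\gamma)$ spans $\ft^*$. Only finitely many polygons have this property. Thus $\cM$ is a Deligne--Mumford stack of finite type. It is separated by Corollary \ref{cr:sep}.

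By Corollary \ref{cr:subm}, the restriction of $\Phi$ to $\cX_\gamma$ is a submersion along $\cM_\gamma$. The stack $\cX$ is smooth, so $\Phi\colon\cX\to\ft$ is a submersion there as well. Hence $\cM$ is smooth of dimension $D-2r$. By Corollary \ref{cr:codim}, $\cM_\gamma$ is a smooth substack of codimension $D/2-n(\gamma)$. By Theorem \ref{th:HS} and Proposition \ref{pr:fiber}, its cohomology is generated by Chern classes and has the Poincar\'e polynomial \eqref{eq:HS}.

Order the nonempty strata so that $\sum_i\dim\cU_{\nu_i}$ is nondecreasing. Then the union of any initial segment is open, and its last stratum is closed in it. No stratum has odd cohomology, so the Gysin sequences break into short exact sequences. It follows that $H^*(\cM(d),\Q)$ is spanned by algebraic classes, and that its Poincar\'e polynomial is
\[
\sum_{\deg\gamma=d}t^{D-2n(\gamma)}\cdot t^{2(n(\gamma)-r)}\,\sH_\gamma(t^{-2}).
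\]
This is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:degree}]
Call $x\in p+\Lambda$ \emph{central} if $|\ang{\alpha,x}|<1$ for all $\alpha\in R$. This means that $x=wp'$, with $w\in W$ and $p'$ in the open fundamental alcove. The group $W\ltimes Q$ acts simply transitively on alcoves. Hence every coset of $Q$ in $p+\Lambda$ contains exactly one central point.

(1) The polygons of degree $d$ are those which start in a coset $wp'+Q$, where $wp'$ is central. The map $x\mapsto w^{-1}x-p'+p$ takes them bijectively to the polygons of degree $0$. For $\nu\in\Lambda$ the numbers $\ang{\alpha,p'+\nu}$ and $\ang{\alpha,p+\nu}$ have the same sign. So this bijection changes $\cA(\gamma)$ only by $w^{-1}$ and by signs, and it preserves $\sH_\gamma$.

(2) If $\sum\lambda_i\notin Q$, there are no polygons. Assume that $\sum\lambda_i\in Q$. If $\sH_\gamma$ is nonzero, it is monic of degree $n(\gamma)-r$. By \eqref{eq:main}, the number of components of $\cM(d)$ is then the number of polygons of degree $d$ such that $\cA(\gamma)$ spans and $n(\gamma)=D/2$. The last equality says that each edge crosses every root hyperplane to which it is not parallel. Equivalently,
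\begin{equation}\label{eq:open}
0<\ang{\alpha,x_{i-1}}<1\qquad\text{whenever }\ang{\alpha,\mu_i}=1 .
\end{equation}

The root spaces with $\ang{\alpha,\mu_i}=\pm1$ generate a nonzero ideal of the simple Lie algebra $\operatorname{Lie}G$. So the roots with $\ang{\alpha,\mu_i}=1$ span $\ft^*$, and every root orthogonal to $\mu_i$ is a difference of two of them. Therefore \eqref{eq:open} implies that $\cA(\gamma)$ spans and that all vertices are central. The cosets of the vertices are determined by $d$, so there is at most one such polygon.

To construct it, start from the central point $x_0$ of degree $d$. Given a central point $x_{i-1}$, let $\mu_i$ be the element of $W\lambda_i$ in the closure of its Weyl chamber. Then \eqref{eq:open} holds and $x_i=x_{i-1}-\mu_i$ is again central. Finally $x_k=x_0$, because both are central and they lie in the same coset.
\end{proof}

We finish with two examples.

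\begin{corollary}
Let $G=\mathrm{PGL}_2$ and $k=2m$. The nonzero Betti numbers of $\cM(d)$ are
\[
b_{2j}=\sum_{i=0}^j\binom{2m}{i},\qquad 0\le j\le m-1 .
\]
\end{corollary}

\begin{proof}
A polygon is a closed walk of length $2m$ on $\frac12+\Z$. If it crosses the origin $2e$ times, then $\sH_\gamma=1+q+\dots+q^{e-1}$. Let $e\ge1$. A walk which starts with an upward crossing is determined by the $2e$ Dyck paths following its crossings. Their total length is $2m-2e$, so there are $\frac em\binom{2m}{m-e}$ such walks. Counting walks with a marked upward crossing, we find $2\binom{2m}{m-e}$ walks in all. Half of them have degree $d$. Now apply \eqref{eq:main} with $D-2r=2m-2$.
\end{proof}

For $m=2$ this gives $1+5t^2$, the Poincar\'e polynomial of the rank two parabolic Hitchin system on the sphere with four punctures, as the Nahm transform predicts.

Now let $G=\mathrm{SO}_5$, so that $\Lambda=\Z^2$, and take $k=2$, $\lambda_1=\lambda_2=(1,0)$ and $p=(\frac12,\frac14)$. The root hyperplanes are the two axes and the two diagonals. A polygon of degree $d$ is a unit segment traversed twice. The horizontal segment from $(-\frac12,\frac14)$ to $(\frac12,\frac14)$ crosses three lines and contributes $q+2$. The two vertical segments from $(\pm\frac12,-\frac34)$ to $(\pm\frac12,\frac14)$ cross two lines and contribute $1$ each. Every other segment crosses at most one line. Hence $\cM(d)$ is a surface with Poincar\'e polynomial $1+4t^2$.

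\end{document}
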